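# Generic Finsler metrics have maximal holonomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every connected manifold of dimension $n\ge2$, the Finsler metrics whose restricted holonomy group is $C^\infty$-dense in $\mathrm{Diff}_0(S^{n-1})$ form an open and dense set. We also show that the holonomy group itself never contains $\mathrm{Diff}_0(S^{n-1})$. Together, these results settle a conjecture of Hubicska, Matveev and Muzsnay. The main tool is a Stone–Weierstrass theorem for closed groups of diffeomorphisms. It also shows that on every closed connected manifold, the flows of a generic pair of vector fields generate a dense subgroup of $\mathrm{Diff}_0$.

## 1. Introduction

Manifolds are smooth and have no boundary. For a closed manifold $N$, the space $\mathfrak X(N)$ of vector fields and the group $\mathrm{Diff}(N)$ carry the $C^\infty$ topology. The identity component of $\mathrm{Diff}(N)$ is $\mathrm{Diff}_0(N)$.

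Let $M$ be connected, of dimension $n\ge2$. Finsler metrics on $M$ are smooth and strongly convex off the zero section. We identify the indicatrix at $x$ with the sphere $S_x$ of rays in $T_xM$. Nonlinear parallel transport along piecewise smooth loops defines the holonomy group $\mathrm{Hol}_x\subset\mathrm{Diff}(S_x)$. Contractible loops define the restricted holonomy group $\mathrm{Hol}^0_x\subset\mathrm{Diff}_0(S_x)$. A metric has **maximal holonomy** if
$$\overline{\mathrm{Hol}^0_x}=\mathrm{Diff}_0(S_x).$$
This property does not depend on $x$.

### Previous results

Muzsnay and Nagy [MN] showed that the flows of the curvature vector fields, and of their covariant derivatives, lie in the closure of the holonomy group. For the Funk disc these fields generate a Lie algebra containing the Witt algebra, and maximal holonomy follows.

Further surfaces with maximal holonomy were found in [MN2, HM]. Mezrag and Muzsnay [MM] gave examples in all dimensions, including the Funk and Bryant–Shen metrics. All these examples are projectively flat and have constant flag curvature.

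For general metrics, the best result I know is due to Hubicska, Matveev and Muzsnay [HMM]. They found a set of metrics with *infinite-dimensional* holonomy that is open and dense in every $C^m$ topology, $m\ge8$. They conjectured that

> "in the generic case, the holonomy group of a Finsler manifold coincides with the full diffeomorphism group of the indicatrix."

### New results

We topologize Finsler metrics as functions on the unit sphere bundle of an auxiliary Riemannian metric.

**Theorem A.** Let $M$ be a connected manifold of dimension $n\ge2$.

1. The set of all Finsler metrics with maximal holonomy is open in the compact-open $C^7$ topology and dense in the Whitney $C^\infty$ topology.
2. For some $\ell=\ell(n)$, there is a Whitney $C^\ell$-open, Whitney $C^\infty$-dense set of metrics whose restriction to *every* nonempty connected open subset of $M$ has maximal holonomy.
3. Statements 1 and 2 hold within the class of reversible metrics, with $S_x$ replaced by $\mathbb P(T_xM)$.
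4. For every Finsler metric, $\mathrm{Hol}_x\cap\mathrm{Diff}_0(S_x)$ is meagre in $\mathrm{Diff}_0(S_x)$. In particular, it is a proper subgroup.

Thus the conjecture holds in the sense in which maximality is proved for the known examples, namely for the closure. Without the closure it fails for every metric. The closure of the unrestricted group is determined in Remark 6.

We use the tangency principle of [MN]. For a generic metric there is no explicit dense algebra to compute, so we replace that computation by a criterion of finite order.

Call a linear subspace $V\subset\mathfrak X(N)$ **separating** if:

- **(S1)** for all $p\ne q$, the evaluation map $V\to T_pN\oplus T_qN$ is onto;
- **(S2)** for all $p$, every 3-jet of a vector field at $p$ is the jet of an element of $V$.

For a closed subgroup $\Gamma\subset\mathrm{Diff}(N)$, put
$$\mathrm{Lie}(\Gamma)=\{X\in\mathfrak X(N):\exp(tX)\in\Gamma\text{ for all }t\in\mathbb R\}.$$

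**Theorem B.** Let $N$ be a closed connected manifold of dimension $d\ge1$, and let $\Gamma\subset\mathrm{Diff}(N)$ be a closed subgroup. Then $\Gamma\supset\mathrm{Diff}_0(N)$ if and only if $\mathrm{Lie}(\Gamma)$ is separating.

Condition (S2) at one point is what [HMM] use to obtain infinite dimension. It does not imply density, even when it holds everywhere: the centralizer of the antipodal map of a sphere satisfies (S2). Nor can 3-jets be replaced by 2-jets in general, as $\mathrm{PSL}_2(\mathbb R)\subset\mathrm{Diff}(S^1)$ shows.

**Theorem C.** Let $N$ be a closed connected manifold of positive dimension. The pairs $(X,Y)\in\mathfrak X(N)^2$ whose flows generate a dense subgroup of $\mathrm{Diff}_0(N)$ form a $C^4$-open, $C^\infty$-dense set.

Generic pairs were known to give controllability of points (Lobry [L]) and of finite ensembles of points (Agrachev–Sarychev [AS]). Jiang and Chen [JC] recently constructed pairs generating a dense subgroup on compact homogeneous spaces; their pairs even generate all algebraic vector fields. For arbitrary closed manifolds, Lukatskii showed that finitely many fields suffice (see [JC, §1]).

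## 2. Preliminaries

In Sections 2, 3 and 6, $N$ is closed and connected, of dimension $d\ge1$. We write $L_XY=[X,Y]$. Besides standard facts on ODEs and Sobolev spaces, we use three known results.

**(F1)** If $\varphi_t$ is a smooth curve in a closed subgroup $\Gamma\subset\mathrm{Diff}(N)$ and $\varphi_0=\mathrm{id}$, then $\dot\varphi_0\in\mathrm{Lie}(\Gamma)$. Indeed, $(\varphi_{t/k})^k\to\exp(t\dot\varphi_0)$; see [MN, Proposition 4.2].

Applying (F1) to $\exp(tX)\exp(tY)$ shows that $\mathrm{Lie}(\Gamma)$ is a linear space. It is closed and invariant under pullback by $\Gamma$. Hence it is a Lie algebra.

**(F2)** The group $\mathrm{Diff}_0(N)$ is simple [T]. It is therefore generated by flows, since these generate a nontrivial normal subgroup.

**(F3)** Consider sections of a vector bundle over a manifold $B$, and the manifold of $r$-tuples of their $\ell$-jets at distinct points. Let $\Sigma$ be a subset covered by countably many submanifolds of codimension greater than $r\dim B$. Then the sections whose $r$-tuples of jets all avoid $\Sigma$ are residual in the Whitney $C^\infty$ topology, and residual sets are dense. This is a case of the Thom–Mather transversality theorem [GG, Ch. II, §§3–4].

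We also recall that, for $m\ge a$, the $a\times m$ matrices of rank less than $a$ form a finite union of submanifolds of codimension at least $m-a+1$.

**Lemma 1.** Finite-dimensional separating subspaces exist. The tuples $(X_1,\dots,X_m)$ that span a separating subspace form a $C^3$-open set.

*Proof.* For existence, embed $N$ in a Euclidean space. Multiply finitely many fields spanning $TN$ by all polynomials of degree at most 3.

Condition (S2) is open by compactness. Suppose that tuples $X^{(j)}$ converge in $C^3$ to a separating tuple $X$, but fail (S1) at pairs $(p_j,q_j)$. Passing to a subsequence, assume $(p_j,q_j)\to(p,q)$. Since $X$ satisfies (S1), we have $p=q$. In a chart we may assume $(q_j-p_j)/|q_j-p_j|\to e$. The vectors
$$\Big(X_i^{(j)}(p_j),\ \frac{X_i^{(j)}(q_j)-X_i^{(j)}(p_j)}{|q_j-p_j|}\Big),\qquad 1\le i\le m,$$
do not span $\mathbb R^{2d}$. Their limits $(X_i(p),DX_i(p)e)$ do span, by (S2). This is a contradiction. ∎

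**Lemma 2.** A Lie algebra $\mathfrak g\subset\mathfrak X(N)$ satisfying (S2) realizes all jets of every finite order at every point.

*Proof.* Use coordinates centred at the point. It suffices to show that each monomial field $x^\beta\partial_j$ agrees with an element of $\mathfrak g$ up to $O(|x|^{|\beta|+1})$. For $|\beta|\le3$ this is (S2). For $|\beta|\ge4$, use induction and the identity (without summation)
$$[x_ix_j\partial_j,\ x^\alpha\partial_j]=(\alpha_j-1-\delta_{ij})\,x_ix^\alpha\partial_j,\qquad \alpha=\beta-e_i.$$
If $\beta_j\notin\{0,3\}$, take $i=j$; the coefficient is $\beta_j-3\neq0$. Otherwise take $i\ne j$ with $\beta_i>0$; the coefficient is $\beta_j-1\ne0$. ∎

**Lemma 3.** The real associative algebra generated by the operators $L_X$, $X\in\mathfrak X(N)$, contains every smooth bundle endomorphism of $TN$.

*Proof.* Fix $X$, and write $f'=Xf$ and $Y'=[X,Y]$. Since $L_{fX}Y=fY'-(Yf)X$, we have
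$$L_{fX}L_{gX}Y=fgY''+fg'Y'-\big(f\,Y'(g)+f\,Y(g')+g\,Y'(f)-f'\,Y(g)\big)X.$$
Substituting $(f,g)=(h^2,1),(h,h),(1,h^2)$ gives
$$\big(L_{h^2X}L_X-2L_{hX}^2+L_XL_{h^2X}\big)Y=-4(Xh)(Yh)X.\tag{1}$$
So the algebra contains the endomorphisms $(Xh)\,X\otimes dh$. Their real span is a $C^\infty(N)$-module: replace $X$ by $(1\pm f)X$ and subtract. Their values span $\mathrm{End}(T_pN)$ at every $p$. A partition of unity finishes the proof. ∎

Second differences such as (1) are familiar from the representation theory of vector fields; compare the "differentiators" of [BF].

## 3. Proof of Theorem B

Necessity is clear. Suppose that $\mathfrak g=\mathrm{Lie}(\Gamma)$ is separating. By (F2), it suffices to prove $\mathfrak g=\mathfrak X(N)$.

Fix a Riemannian metric on $N$. Let $\mathcal H$ be the closure of $\mathfrak g$ in the real Hilbert space $L^2(N;TN)$. Let $P$ be the orthogonal projection onto $\mathcal H$, and put $Q=1-P$. A dagger denotes the adjoint, and $H^s$ denotes the Sobolev space of order $s$. An operator is *smoothing* if it has a smooth Schwartz kernel, or equivalently if it is bounded from $H^{-s}$ to $H^s$ for every $s$.

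Steps 1–5 prove $Q=0$. The use of iterated commutators to control a kernel follows the idea of Beals' characterization of pseudodifferential operators [B].

### Step 1. Commutators with $P$

Let $X\in\mathfrak g$, and let $U_t$ be pullback by $\exp(tX)$. Then $U_t\mathcal H=\mathcal H$, so
$$QU_tP=0,\qquad PU_{-t}^\dagger Q=0.$$
By change of variables, $A_t=U_{-t}^\dagger U_{-t}$ is a bundle endomorphism. It depends smoothly on $t$, and $A_0=1$. Since $U_{-t}^\dagger=A_tU_t$, we obtain
$$[U_t,P]=-PU_tQ=P(A_t-1)U_tQ.$$
Pair this identity with two smooth fields, divide by $t$, and let $t\to0$. This gives
$$[L_X,P]=P\dot A_0Q\tag{2}$$
as operators from smooth fields to distributions.

Suppose $P$ is bounded on $H^s$ for some integer $s\ge0$. Then (2) gives $\|L_XPu\|_{H^s}\le C_X\|u\|_{H^{s+1}}$ for smooth $u$. Finitely many $X\in\mathfrak g$ span $TN$, so $P$ is bounded on $H^{s+1}$. By induction and duality, $P$ is bounded on $H^s$ for every $s\in\mathbb Z$. In particular it preserves smooth fields, and (2) implies
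$$QL_XP=0\qquad(X\in\mathfrak g).\tag{3}$$

Let $\mathcal A$ be the algebra generated by $P$ and the smooth bundle endomorphisms. Its elements are bounded on $L^2$. The commutator of $L_X$ with a bundle endomorphism is a bundle endomorphism. So (2) and the Leibniz rule give
$$[L_X,\mathcal A]\subset\mathcal A\qquad(X\in\mathfrak g).\tag{4}$$

### Step 2. Regularity of kernels

For $T\in\mathcal A$, the Schwartz kernel $K_T(x,y)$ is a distribution on $N\times N$ with values in $\mathrm{Hom}(T_yN,T_xN)$. It belongs to $H^{-d}$, because $T(1+\Delta)^{-d/2}$ is Hilbert–Schmidt. Here $\Delta$ is the nonnegative connection Laplacian.

Let $\mathcal M$ consist of the finite sums of scalar distributions $\sigma\cdot K_T$, where $T\in\mathcal A$ and $\sigma$ is a smooth section of the dual bundle. It is a $C^\infty(N\times N)$-module contained in $H^{-d}(N\times N)$.

Put $\widetilde X(x,y)=(X(x),X(y))$. In local frames, the kernel of $[L_X,T]$ is $\widetilde XK_T$ plus terms of order zero in $K_T$. Thus (4) gives
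$$\widetilde X\mathcal M\subset\mathcal M\qquad(X\in\mathfrak g).$$

Let $I$ be the ideal of smooth functions vanishing on the diagonal. We claim that for $\rho\in I$ and $V\in\mathfrak X(N\times N)$, the field $\rho V$ is a finite combination, with smooth coefficients, of fields $\widetilde X$ with $X\in\mathfrak g$.

The claim is local. Off the diagonal it follows from (S1). Near $(p,p)$, use coordinates $(x,z)$ with $z=y-x$. Then
$$\widetilde X=X^a(x)\,\partial_{x^a}+\mu^a_b(x,z)\,z^b\partial_{z^a},\qquad \mu(x,0)=DX(x),$$
with $\mu$ smooth. Choose $d+d^2$ elements of $\mathfrak g$ whose 1-jets at $p$ form a basis. Their coefficient matrix $(X^a,\mu^a_b)$ is invertible near $(p,p)$. Hence all the fields $\partial_{x^a}$ and $z^b\partial_{z^a}$ are combinations of the required kind. Since $I$ is locally generated by the $z^b$, the claim follows.

Consequently $I\cdot V\mathcal M\subset\mathcal M$. Therefore $V(I^k\mathcal M)\subset I^{k-1}\mathcal M$ for every $V$ and every $k\ge1$. Induction on $k$ yields
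$$I^k\mathcal M\subset H^{k-d}(N\times N).\tag{5}$$

### Step 3. $QL_ZP$ is smoothing for every $Z\in\mathfrak X(N)$

Fix $k\ge1$. By Lemma 2 and a partition of unity, there are finitely many $X_i\in\mathfrak g$ and $f_i\in C^\infty(N)$ such that
$$j^k_xZ=\sum_if_i(x)\,j^k_xX_i\qquad\text{for all }x\in N.$$
Put
$$T_k=QL_Z-\sum_if_i\,QL_{X_i},\qquad Z_x(y)=Z(y)-\sum_if_i(x)X_i(y).$$
By (3), $T_kP=QL_ZP$. By Taylor's formula, the local components of $Z_x(y)$ belong to $I^{k+1}$.

Integration by parts in $y$ shows that the kernel of $T_k$ is locally a sum, with smooth coefficients, of terms of the types
$$Z_x\,\partial_yK_Q,\qquad(\partial_yZ_x)\,K_Q,\qquad Z_x\,K_Q.$$
By Step 2, their components belong to $I^k\mathcal M$. Taking $k=2s+d$ in (5), we see that $T_k$ has a kernel in $H^{2s}$. It is therefore bounded from $H^{-s}$ to $H^s$, and so is $T_kP=QL_ZP$. As $s$ is arbitrary, $QL_ZP$ is smoothing.

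### Step 4. $Q$ is smoothing

The differential operators $D$ on $TN$ for which $QDP$ is smoothing form an algebra, because
$$QDD'P=(QDP)D'P+QD(QD'P).$$
By Step 3 and Lemma 3, this algebra contains every smooth bundle endomorphism $A$. Hence
$$[A,P]=QAP-(QA^\dagger P)^\dagger\quad\text{is smoothing.}\tag{6}$$

In particular, $(f(x)-f(y))K_P(x,y)$ is smooth for every $f\in C^\infty(N)$. So $K_P$ is smooth off the diagonal. Near the diagonal, in an orthonormal frame, the matrices $\kappa_a=z^aK_P$ are smooth. We claim that $\kappa_a=z^a\kappa$ for a single smooth matrix $\kappa$.

- If $d\ge2$, the identities $z^b\kappa_1=z^1\kappa_b$ show that $\kappa_1$ vanishes on $\{z^1=0\}$. Thus $\kappa_1=z^1\kappa$, and then $\kappa_b=z^b\kappa$.
- If $d=1$, the kernel $K_P$ is a real symmetric scalar distribution. Thus $\kappa_1=(y-x)K_P$ is antisymmetric. It vanishes on the diagonal and is therefore divisible by $z^1$.

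The local functions $\kappa$ agree with $K_P$ off the diagonal. Together with $K_P$ there, they define a global smooth kernel. Subtract the corresponding operator from $P$. The difference preserves smooth fields and commutes with multiplication by functions, so it is a smooth bundle endomorphism $C$.

A smoothing bundle endomorphism is zero. Hence (6) implies that $C$ is scalar, and $P^2=P$ implies $C^2=C$. Since $N$ is connected, $C=0$ or $C=1$. So $P$ or $Q$ is smoothing.

A smoothing projection is compact and therefore has finite rank. By Lemma 2, $P$ has infinite rank. Hence $Q$ is smoothing, and $\mathcal H^\perp$ is a finite-dimensional space of smooth fields.

### Step 5. $Q=0$

Since $\mathfrak g$ is a Lie algebra, $\mathcal H^\perp$ is invariant under $L_X^\dagger$ for $X\in\mathfrak g$. Write its elements in coordinates as covector densities, so that the pairing with $Y$ is $\int w_aY^a\,dx$. Then
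$$(L_X^\dagger w)_a=-\partial_b(X^bw_a)-w_b\,\partial_aX^b.$$

Suppose $0\ne w\in\mathcal H^\perp$, and choose coordinates with $w_1(0)\ne0$. For each $k\ge1$, Lemma 2 gives $X_k\in\mathfrak g$ with $X_k=x_1^k\partial_1+O(|x|^{k+1})$. Then
$$(L_{X_k}^\dagger w)_1=-2k\,w_1(0)\,x_1^{k-1}+O(|x|^k).$$
These elements of $\mathcal H^\perp$ are linearly independent, contradicting Step 4. Thus $\mathfrak g$ is dense in $L^2$.

### Step 6. From $L^2$ to $C^\infty$

We use Gårding's smoothing construction. Choose $X_1,\dots,X_m\in\mathfrak g$ spanning $TN$, and put $\varphi_t=\exp(\sum t_iX_i)\in\Gamma$ for $t\in\mathbb R^m$. Let $\psi_\varepsilon$ be a smooth probability density supported in $\{|t|<\varepsilon\}$, and define
$$\mathcal S_\varepsilon Y=\int\psi_\varepsilon(t)\,\varphi_t^*Y\,dt.$$
This operator preserves $\mathfrak g$, because $\mathfrak g$ is closed and $\Gamma$-invariant.

The map $(x,t)\mapsto(x,\varphi_t(x))$ is a submersion for small $|t|$. Integration along its fibres shows that $\mathcal S_\varepsilon$ has a smooth kernel for small $\varepsilon$. It is then continuous from $L^2$ to $\mathfrak X(N)$, so Step 5 gives $\mathcal S_\varepsilon(L^2)\subset\mathfrak g$.

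For smooth $Y$ we have $\mathcal S_\varepsilon Y\to Y$ in $C^\infty$ as $\varepsilon\to0$. Hence $Y\in\mathfrak g$. This proves Theorem B. ∎

**Corollary 4.** Let $\Gamma\subset\mathrm{Diff}_0(N)$ be a subgroup, and let $\mathfrak a\subset\mathrm{Lie}(\overline\Gamma)$ be a nonzero $\Gamma$-invariant linear subspace. Then $\Gamma$ is dense in $\mathrm{Diff}_0(N)$ if and only if $\mathfrak a$ contains a finite-dimensional separating subspace.

*Proof.* Sufficiency follows from Theorem B. Conversely, suppose $\Gamma$ is dense. Then $\overline{\mathfrak a}$ is invariant under $\mathrm{Diff}_0(N)$, and hence under every $L_Z$. By Lemma 3, it is invariant under all bundle endomorphisms. Its elements have no common zero, since $\mathrm{Diff}_0(N)$ is transitive. It is therefore a $C^\infty(N)$-module whose values span every tangent space. Thus $\overline{\mathfrak a}=\mathfrak X(N)$, and Lemma 1 applies. ∎

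## 4. Holonomy: openness and meagreness

We treat general and reversible metrics together. Let $B\to M$ be the bundle of rays in $TM$ in the first case, and the bundle of lines in the second. Its fibres $N_x$ are closed connected manifolds of dimension $n-1$.

In coordinates $(x,y)$ on $TM$, put
$$E=\tfrac12F^2,\qquad g_{ij}=E_{y^iy^j},\qquad G^i=\tfrac12g^{il}\big(y^jE_{x^jy^l}-E_{x^l}\big),\qquad G^i_j=\partial_{y^j}G^i.\tag{7}$$
The horizontal lifts, the curvature fields, and the covariant derivative of a vertical field $\xi$ are
$$\delta_j=\partial_{x^j}-G^i_j\partial_{y^i},\qquad R_{jk}=[\delta_j,\delta_k],\qquad\nabla_j\xi=[\delta_j,\xi].$$
The fields $\delta_j$ annihilate $E$ and are invariant under positive dilations. For reversible metrics they are also invariant under $y\mapsto-y$. Thus they and their brackets descend to $B$. Write $\tau_c$ for parallel transport in $B$ along a path $c$.

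Let $\mathfrak a_x\subset\mathfrak X(N_x)$ be the span of the Ambrose–Singer fields
$$\tau_c^*R(u,v),\qquad c(0)=x,\quad u,v\in T_{c(1)}M,\tag{8}$$
where $R(u,v)=u^jv^kR_{jk}$. This space is invariant under the holonomy group. The next lemma is the tangency principle of [MN]; we include the short proof.

**Lemma 5.** The algebra $\mathrm{Lie}(\overline{\mathrm{Hol}^0_x})$ contains $\mathfrak a_x$ and all the fields $\nabla_{i_1}\cdots\nabla_{i_s}R_{jk}|_{N_x}$.

*Proof.* Let $\Phi(s,t)$ be transport around the coordinate rectangle at $x$ with sides $se_j$ and $te_k$. Then $\Phi(s,0)=\Phi(0,t)=\mathrm{id}$ and $\partial_s\partial_t\Phi(0,0)=\pm R_{jk}$. By (F1), $\partial_s\Phi(0,t)$ belongs to the algebra. Since the algebra is closed, so does $R_{jk}|_{N_x}$.

Parallel transport conjugates the restricted holonomy groups at different points. Hence the algebra contains all the fields (8). Finally, $\nabla_{i_1}\cdots\nabla_{i_s}R_{jk}$ is the mixed derivative $\partial_{t_1}\cdots\partial_{t_s}$ at $t=0$ of
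$$(\exp t_1\delta_{i_1})^*\cdots(\exp t_s\delta_{i_s})^*R_{jk}.$$
The restriction of this family to $N_x$ lies in $\mathfrak a_x$, so its derivatives lie in $\overline{\mathfrak a_x}$. ∎

**Proof of openness in Theorem A(1) and its reversible version.** Suppose $F$ has maximal holonomy. Then $\mathfrak a_x\ne0$, since a flat connection has trivial restricted holonomy. By Corollary 4, finitely many fields of the form (8) span a separating subspace. Fix the paths and vectors defining them.

Perturb $F$ slightly in $C^7$ over a compact neighbourhood of these paths. The coefficients $G^i_j$ involve three derivatives of $E$, so they change slightly in $C^4$. Hence the transports change slightly in $C^4$, and the curvature fields change slightly in $C^3$. The chosen fields (8) therefore change slightly in $C^3$.

By Lemma 1, they still span a separating subspace. Lemma 5 and Theorem B show that the perturbed metric has maximal holonomy. ∎

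**Proof of Theorem A(4).** Fix a complete Riemannian metric on $M$. The loops at $x$ of length at most $L$ stay in one compact set. The transport equation is linear in $\dot c$. Gronwall's inequality, applied to its variational equations, therefore bounds the $C^k$ norms of $\tau_c$ and $\tau_c^{-1}$ by constants depending only on $k$ and $L$.

By Arzelà–Ascoli, these transports form a relatively compact subset of $\mathrm{Diff}(S_x)$. Thus $\mathrm{Hol}_x$ lies in a countable union of compact sets. The group $\mathrm{Diff}_0(S_x)$ is an infinite-dimensional Fréchet manifold. It is a Baire space, and its compact subsets are nowhere dense. ∎

**Remark 6 (the unrestricted group).** Interpolate linearly between the Finsler connection and the Levi-Civita connection of an auxiliary metric, both regarded as connections on the bundle of rays. This makes each holonomy map isotopic to an element of $O(n)$, whose determinant is the orientation character of the loop. Hence, for a metric with maximal holonomy,
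$$\overline{\mathrm{Hol}_x}=\begin{cases}\mathrm{Diff}_0(S_x)&\text{if $M$ is orientable},\\ O(n)\cdot\mathrm{Diff}_0(S_x)&\text{otherwise.}\end{cases}$$
No Finsler metric on $M$ has a larger holonomy closure.

## 5. Holonomy: density

Let $\nu=(n-1)\binom{n+2}{3}$, the dimension of the space of 3-jets of vector fields at a point of $N_x$. Put
$$m=\nu+4n,\qquad\ell=m+7,$$
and define
$$\mathfrak r_x=\mathrm{span}\{\nabla_{i_1}\cdots\nabla_{i_s}R_{jk}|_{N_x}:0\le s\le m\}.$$
By the Leibniz rule, $\mathfrak r_x$ does not depend on the chart on $M$. The generators involve at most $m+4$ derivatives of $E$. Their 3-jets at a point are therefore smooth functions of the $\ell$-jet of $E$ there.

**Proposition 7.** The metrics for which $\mathfrak r_x$ is separating for every $x\in M$ form a Whitney $C^\ell$-open, Whitney $C^\infty$-dense set. The same holds within the class of reversible metrics.

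Apply Lemma 5 and Theorem B to the restriction of such a metric to any connected open subset. This gives Theorem A(2), the density assertion in A(1), and their reversible versions. So Proposition 7 completes the proof of Theorem A.

The difficulty is that we may vary only one scalar function $E$, whereas we need to produce arbitrary jets of vector fields. The next two lemmas overcome this.

Fix a tangent space with its energy $E(y)$. Homogeneity will always mean positive homogeneity of the components. For a tuple $h=(h_1,\dots,h_{n-1})$ of 2-homogeneous functions, define
$$\omega(h)=\sum_{a<n}\big(y^a\,dh_a-h_a\,dy^a\big),\qquad\mathcal Dh=\partial_{y^n}\big(g^{il}\omega(h)_l\big)\,\partial_{y^i}.$$

**Lemma 8.** Suppose $y_0\notin\mathbb Re_n$. Let $Y$ be a 1-homogeneous vector field near the ray through $y_0$, with $YE=0$. Then $Y=\mathcal Dh$ near this ray, for some $h$.

*Proof.* Choose a linear hyperplane $\Pi$ containing $y_0$ and transverse to $e_n$. On a conical neighbourhood of $y_0$, solve
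$$\partial_{y^n}W^i=Y^i,\qquad W|_\Pi=0.$$
By uniqueness, $W$ is 2-homogeneous. Put $\omega=g_{il}W^i\,dy^l$ and $\phi=\omega_ly^l=E_{y^i}W^i$. The function $\phi$ is 3-homogeneous, and
$$\partial_{y^n}\phi=g_{ni}W^i+YE=\omega_n.$$
Thus there are 2-homogeneous functions $h_a$ with
$$d\phi-\omega=2\sum_{a<n}h_a\,dy^a.$$
Contracting with $y$ and using Euler's identity gives $\phi=\sum_{a<n}y^ah_a$. Substituting this back gives $\omega=\omega(h)$. Hence $\mathcal Dh=\partial_{y^n}W=Y$. ∎

Every germ of a vector field on $N_x$ is represented by such a $Y$: lift it to the indicatrix and extend it homogeneously.

Now consider the following $m$ fields, whose restrictions to $N_x$ belong to $\mathfrak r_x$:
$$\xi_k=\sum_{a<n}\nabla_a^{\,k-2}R_{an},\qquad3\le k\le m+2.$$

**Lemma 9.** Fix $k\ge3$, and replace the germ of $E$ at $(x_0,y_0)$ by
$$E+\frac1{k!}\sum_{a<n}(x^a-x_0^a)^k\,h_a(y).\tag{9}$$
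On the fibre over $x_0$, this leaves $\xi_j$ unchanged for $j<k$ and adds $-\frac12\mathcal Dh$ to $\xi_k$.

*Proof.* Among the functions $\partial_x^\alpha E(x_0,\cdot)$, only the pure derivatives $\partial_{x^a}^kE$ with $a<n$ change. They change by $h_a$. The field $\xi_j$ involves derivatives of $E$ of order at most $j$ in $x$. This proves the first assertion.

Modulo terms involving only derivatives of $E$ of order less than $k$ in $x$,
$$(\nabla_a^{\,k-2}R_{an})^i\equiv\partial_{x^a}^{k-2}\partial_{x^n}G^i_a-\partial_{x^a}^{k-1}G^i_n.$$
Since $k\ge3$, every derivative of $x$-order $k$ in the first term contains both $\partial_{x^a}$ and $\partial_{x^n}$. So that term is unchanged. By (7), the change in $\partial_{x^a}^{k-1}G^i$ is
$$\tfrac12g^{il}\big(y^a\,\partial_{y^l}h_a-\delta^a_l\,h_a\big)\qquad\text{(no sum over $a$)}.$$
Apply $-\partial_{y^n}$ and sum over $a<n$. ∎

**Proof of Proposition 7.** Dividing by an auxiliary Riemannian energy, we regard $E$ as a function on $B$. Finsler metrics then form a Whitney open subset of $C^\infty(B)$. We work in the open set of $\ell$-jets on which $E>0$ and $(g_{ij})$ is positive definite. Note that $\dim B=2n-1$.

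*Condition (S2).* Let $\Sigma_1$ be the set of jets, at points $(x,p)\in B$, for which $\mathfrak r_x$ fails to realize all 3-jets at $p$. Near a given jet, choose coordinates on $M$ in which $e_n$ is not parallel to $p$. Choose also local fibre coordinates on $B$. Consider the smooth map
$$\Psi:j^\ell_{(x,p)}E\longmapsto\big(j^3_p\xi_3,\dots,j^3_p\xi_{m+2}\big)\in(\mathbb R^\nu)^m,$$
where the jets on the right are taken along the fibre.

By Lemmas 8 and 9, the variations (9) of level $k$ change the entry $j^3_p\xi_k$ arbitrarily and leave the earlier entries fixed. On these variations, the differential of $\Psi$ is thus block triangular with surjective diagonal blocks. Hence $\Psi$ is a submersion, even when the source point is held fixed.

Locally, $\Sigma_1$ lies in the preimage of the matrices of rank less than $\nu$. It is therefore covered by countably many submanifolds of codimension at least
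$$m-\nu+1=4n+1>\dim B.$$

*Condition (S1).* Consider the submanifold of pairs of jets at points $(x,p),(x,q)$ of the same fibre, with $p\ne q$. Let $\Sigma_2$ be its subset on which $\mathfrak r_x\to T_pN_x\oplus T_qN_x$ is not onto.

Near a given pair, choose coordinates in which $e_n$ is parallel to neither $p$ nor $q$. The two jets vary independently. By the preceding argument, the map to
$$\big(\xi_k(p),\xi_k(q)\big)_{3\le k\le m+2}\in(\mathbb R^{2n-2})^m$$
is a submersion on this submanifold. Since $2n-2\le\nu$, the set $\Sigma_2$ is covered by countably many submanifolds of codimension at least $4n+1>2\dim B$.

By (F3) with $r=1$ and $r=2$, a residual set of metrics avoids both $\Sigma_1$ and $\Sigma_2$. This proves density.

*Openness.* Take a metric for which every $\mathfrak r_x$ is separating. Cover $M$ by a locally finite family of compact sets $K_\alpha$, each contained in a chart. As $x$ ranges over $K_\alpha$, the generators of $\mathfrak r_x$ form a compact family of separating tuples on the model fibre.

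By Lemma 1, there is $\varepsilon_\alpha>0$ such that these tuples remain separating under every change of $E$ that is smaller than $\varepsilon_\alpha$ in $C^\ell$ over $K_\alpha$. These conditions define a Whitney $C^\ell$ neighbourhood. ∎

## 6. Proof of Theorem C

Let $\Gamma$ be the group generated by the flows of $X$ and $Y$.

*Openness.* Suppose $\Gamma$ is dense. Apply Corollary 4 to the span of the fields $\gamma^*X$ and $\gamma^*Y$, $\gamma\in\Gamma$. Finitely many of these fields span a separating subspace.

Each $\gamma$ involved is a finite product of flows. Keep their order and times fixed. A $C^4$-small change of $(X,Y)$ then changes the chosen fields by a $C^3$-small amount. Lemma 1 and Theorem B show that the new group is dense.

*Density.* Put $\nu=d\binom{d+3}{3}$ and $m=\nu+2d$. Let $V$ be the span of the iterated brackets of $X$ and $Y$ of length at most $4m$. Then $V\subset\mathrm{Lie}(\overline\Gamma)$. We work with jets of $(X,Y)$ of order $4m+2$.

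Jets with $X(p)=Y(p)=0$ have codimension $2d>d$, so a generic pair avoids them by (F3). Near any remaining jet, or any pair of remaining jets at distinct points, choose $c\in\mathbb R$ such that $Z=X+cY$ is nonzero at the source points. Use the jets of $(Z,Y)$ as independent variables.

In flow-box coordinates for $Z$, we have $L_Z^{4k}Y=\partial_1^{4k}Y$. The multi-indices $4ke_1+\alpha$, with $0\le k<m$ and $|\alpha|\le3$, are distinct. So, for fixed $Z$, the linear map from the jet of $Y$ to the 3-jets of these $m$ fields is onto, independently at each source point.

As in Section 5, the jets at which $V$ fails (S2), and the pairs of jets at which it fails (S1), are covered by countably many submanifolds of codimension at least $m-\nu+1=2d+1$. By (F3), $V$ is separating for a residual set of pairs. Theorem B completes the proof. ∎
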